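\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathcal B}

\begin{document}
\title[Operator spaces of small dimension]{Hyperrigidity and operator spaces\\ of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $OS_n$ be the set of $n$-dimensional operator spaces, with the completely bounded Banach--Mazur metric. Junge and Pisier proved that $OS_n$ is not separable for $n\geq 3$, and left the case $n=2$ open. We show, by means of hyperrigidity, that $OS_2$ is not separable, and that the minimal and maximal $C^*$-norms of $\B(H)\otimes\B(H)$ differ on a tensor of rank two. We also prove that every tensor $t$ of rank $n$ over a pair of $C^*$-algebras satisfies
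$$
\|t\|_{\max}\leq\frac{n+1}{2\sqrt n}\,\|t\|_{\min}.
$$
It follows that the largest exactness constant of an $n$-dimensional operator space, and the modulus of nonseparability of $OS_n$, are both $\frac12\sqrt n+O(n^{-1/2})$. The previous bounds differed by a factor of two.
\end{abstract}

\maketitle

\section{Introduction}\label{S:in}

Junge and Pisier \cite{JP} discovered that for $n\geq3$, no countable list of $n$-dimensional operator spaces approximates all the others. From this they deduced that $\B(H)\otimes\B(H)$ carries more than one $C^*$-norm. Their method rests on $n$-tuples of unitary operators. It gives nothing for $n=2$, and they left that case open (see also \cite[Chapter 21]{PisBook}). We settle it here, and we take up the quantitative question that goes with it: How far can an $n$-dimensional operator space be from every space of matrices?

For operator spaces $E,F$ of the same finite dimension, $d_{\cb}(E,F)$ is the infimum of $\|\phi\|_{\cb}\|\phi^{-1}\|_{\cb}$ over linear isomorphisms $\phi:E\to F$. Its logarithm is a metric on the set $OS_n$ of complete isometry classes of $n$-dimensional spaces. The \emph{exactness constant} $\ex(E)$ is the infimum of $d_{\cb}(E,F)$ over subspaces $F$ of matrix algebras.

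\begin{defn}\label{inDef}
For $n\geq2$ we consider four constants.
\begin{enumerate}
\item[(i)] $\delta(n)$ is the infimum of the numbers $c$ for which there is a countable set $\mathcal N\subseteq OS_n$ such that every $E\in OS_n$ satisfies $d_{\cb}(E,F)\leq c$ for some $F\in\mathcal N$.
\item[(ii)] $e(n)$ is the supremum of $\ex(E)$ over $E\in OS_n$.
\item[(iii)] $\lambda(n)$ is the supremum of $\|t\|_{\max}/\|t\|_{\min}$ over nonzero tensors of rank at most $n$ in $\B(\ell^2)\otimes\B(\ell^2)$.
\item[(iv)] $\Lambda(n)$ is the same supremum, taken in $A\otimes B$ for all pairs of unital $C^*$-algebras $A,B$.
\end{enumerate}
\end{defn}

Thus $OS_n$ is separable iff $\delta(n)=1$. Writing
$$
\kappa(n)=\frac{n}{2\sqrt{n-1}},
$$
the work of Pisier \cite{PisEx}, Junge and Pisier \cite{JP}, and Haagerup and Thorbj{\o}rnsen \cite{HT} shows that
\begin{equation}\label{inEq1}
\kappa(n)\leq\delta(n),\ e(n),\ \lambda(n)\leq\sqrt n .
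\end{equation}
The two sides differ by a factor that tends to $2$, and the left side is $1$ when $n=2$.

Our approach to dimension two comes from Arveson's theory of hyperrigidity \cite{Arv11}. A representation $\pi$ of the $C^*$-algebra generated by an operator system $S$ has the \emph{unique extension property} if $\pi$ is the only unital completely positive (UCP) map that agrees with $\pi$ on $S$. Arveson showed that when every representation has this property, UCP maps that are nearly correct on $S$ must be nearly correct on any given element of $C^*(S)$. Such a system is called \emph{hyperrigid}. For us the point is that a very small space can then control the matrix norms of a large one, uniformly over all representations. This leads to the following two results, proved in Sections \ref{S:ns} and \ref{S:rt}.

\begin{thm}\label{inThm1}
The metric space $OS_2$ is not separable. More precisely, there is a constant $c>1$ with the following properties.
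\begin{enumerate}
\item[(i)] There is a family of $2^{\aleph_0}$ two-dimensional operator spaces, each of the form $\spn\{\one,T\}$, any two of which satisfy $d_{\cb}(E,E')\geq c$.
\item[(ii)] For every separable operator space $X$ there is a two-dimensional operator space $E$ such that $d_{\cb}(E,F)\geq c$ for all two-dimensional subspaces $F\subseteq X$.
\end{enumerate}
\end{thm}

\begin{thm}\label{inThm2}
There are operators $T,b_0,b_1\in\B(\ell^2)$ such that, in $\B(\ell^2)\otimes\B(\ell^2)$,
$$
\|\one\otimes b_0+T\otimes b_1\|_{\max}>\|\one\otimes b_0+T\otimes b_1\|_{\min}.
$$
\end{thm}

\begin{rem}[Relation to the Smith--Ward problem]\label{inRem1}
The closest earlier work is that of Harris \cite{Har1}, \cite{Har2} and Scherer \cite{Sch}, who used hyperrigidity to construct operator systems of dimensions four and three without the lifting property. The idea of storing a tuple of unitaries in a hyperrigid pair of self adjoint matrices is theirs. The pair used in Section \ref{S:hp} is a variant of the one in \cite[Section 2]{Har2}, and we claim no novelty for its hyperrigidity, or for the mere failure of lifting or exactness in low dimensions. Such failures do not by themselves imply nonseparability: they already occur among the finite dimensional subspaces of a single separable $C^*$-algebra. What Theorem \ref{inThm1} requires is the uniform estimate of Section \ref{S:ur}.
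\end{rem}

\vskip0.1in
\noindent
{\bf Sharp growth of the constants.}
The constant $c$ of Theorem \ref{inThm1} is necessarily close to $1$. That is a special case of our third result, which removes the factor of two from (\ref{inEq1}).

\begin{thm}\label{inThm3}
For every $n\geq2$,
$$
\kappa(n)\leq\delta(n)\leq e(n)\leq\Lambda(n)\leq\kappa(n+1),
\qquad
\kappa(n)\leq\lambda(n)\leq\Lambda(n).
$$
In particular, all four constants are $\frac12\sqrt n+O(n^{-1/2})$. For $n=2$ all four are strictly larger than $1$ and at most $3/(2\sqrt2)=1.0606\ldots$. Moreover,
\begin{equation}\label{inEq2}
n+2\leq 4\Lambda(n)^2\leq n+2+\frac1n .
\end{equation}
\end{thm}

The lower bounds $\kappa(n)$ are those of (\ref{inEq1}). The main new assertion is the upper bound $\kappa(n+1)=(n+1)/(2\sqrt n)$. For spaces spanned by $n$ unitaries the same method gives the exact answer $\kappa(n)$ (Corollary \ref{exCor1}). Since $\kappa(2)=1$, this explains why unitaries cannot reach Theorem \ref{inThm1} directly. We do not determine the exact values of the four constants.

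The paper has two parts. Part 1 treats dimension two. We exhibit a hyperrigid system, convert its unique extension property into a uniform estimate, and prove Theorems \ref{inThm1} and \ref{inThm2}. Part 2 is devoted to upper bounds. Its central result, Theorem \ref{grThm1}, controls the maximal norm on $E\otimes B$ by the rate at which products of elements of $E$ grow. Theorem \ref{inThm3} is deduced in Sections \ref{S:ex} and \ref{S:sh}.

Throughout, $C^*$-algebras and their representations are unital. An undecorated $\otimes$ between spaces is the algebraic tensor product, and the \emph{rank} of a tensor is the least number of elementary tensors of which it is the sum. We use Stinespring's theorem, multiplicative domains, and the extension theorems for completely positive and completely bounded maps into $\B(H)$ in the forms found in \cite{Pau}. Recall in particular that a unital complete contraction from a unital subspace of a $C^*$-algebra into $\B(H)$ extends to a UCP map.

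\part{Dimension two}

\section{A hyperrigid pair of matrices}\label{S:hp}

Let $u=(u_1,\dots,u_n)$ be a tuple of unitaries in a $C^*$-algebra, and let $C^*(u)$ be the $C^*$-algebra they generate. Put $r=n+2$, and let $e_{jk}$, $0\leq j,k\leq n+1$, be the matrix units of $M_r$. In $M_r(C^*(u))=M_r\otimes C^*(u)$ we define
\begin{align*}
D&=\sum_{j=0}^{n+1}j\,e_{jj}\otimes\one,\\
G&=\sum_{j=1}^{n+1}(e_{0j}+e_{j0})\otimes\one
+\sum_{j=1}^{n}\bigl(e_{j,j+1}\otimes u_j+e_{j+1,j}\otimes u_j^*\bigr),
\end{align*}
and we set
$$
T(u)=D+iG .
$$
The operators $\one,D,G$ are self adjoint and linearly independent. Each projection $p_j=e_{jj}\otimes\one$ is a polynomial in $D$, and
$$
p_jGp_0=e_{j0}\otimes\one\quad(1\leq j\leq n+1),\qquad
p_jGp_{j+1}=e_{j,j+1}\otimes u_j\quad(1\leq j\leq n).
$$
Hence $D$ and $G$ generate $M_r(C^*(u))$. By Theorem 2.1 of \cite{Arv11}, the next result says that $\spn\{\one,D,G\}$ is hyperrigid. See Remark \ref{inRem1} for its origin.

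\begin{prop}\label{hpProp1}
Let $\pi:M_r(C^*(u))\to\B(H)$ be a representation, and let $\phi:M_r(C^*(u))\to\B(H)$ be a UCP map with $\phi(T(u))=\pi(T(u))$. Then $\phi=\pi$.
\end{prop}

\begin{proof}
Since $\phi$ preserves adjoints, it agrees with $\pi$ on $D$ and $G$. Write $\phi(x)=V^*\sigma(x)V$, where $\sigma$ is a representation on a Hilbert space $K$ and $V:H\to K$ is an isometry. For $x\in\{D,G\}$ and $h\in H$, the vector $V\pi(x)h$ is the orthogonal projection of $\sigma(x)Vh$ onto $VH$. Therefore
\begin{equation}\label{hpEq1}
\|\sigma(x)Vh\|=\|\pi(x)h\|\implies\sigma(x)Vh=V\pi(x)h,
\qquad x\in\{D,G\}.
\end{equation}

Let $h\in\pi(p_0)H$. Then $\langle\sigma(D)Vh,Vh\rangle=\langle\pi(D)h,h\rangle=0$. Since $D\geq0$, the vector $Vh$ lies in $\ker\sigma(D)=\sigma(p_0)K$. We claim that
\begin{equation}\label{hpEq2}
\sigma(D^kG)Vh=V\pi(D^kG)h,\qquad k=0,1,2,\dots.
\end{equation}
Indeed, $D^kGp_0=\sum_{j\geq1}j^ke_{j0}\otimes\one$, so that
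$$
(D^kGp_0)^*(D^kGp_0)=\Bigl(\sum_{j=1}^{n+1}j^{2k}\Bigr)p_0 .
$$
Hence the two sides of (\ref{hpEq2}) have the same norm for every $k$. The case $k=0$ now follows from (\ref{hpEq1}) with $x=G$. The passage from $k$ to $k+1$ follows from (\ref{hpEq1}) with $x=D$, applied to the vector $\pi(D^kG)h$.

Taking linear combinations in (\ref{hpEq2}) gives
$$
\sigma(e_{j0}\otimes\one)Vh=V\pi(e_{j0}\otimes\one)h,\qquad j\geq1,\quad h\in\pi(p_0)H.
$$
Thus $V$ carries $\pi(p_j)H$ into $\sigma(p_j)K$ for every $j\geq0$. Since the $p_j$ sum to $\one$, it follows that $\sigma(p_j)V=V\pi(p_j)$ for all $j$, and so $\sigma(D)V=V\pi(D)$.

Finally, every entry of $G$ is either zero or unitary. Hence $p_jG^2p_j=d_jp_j$, where $d_j$ is the number of nonzero entries in column $j$. For $h\in\pi(p_j)H$ we obtain
$$
\|\sigma(G)Vh\|^2=d_j\|h\|^2=\|\pi(G)h\|^2,
$$
and (\ref{hpEq1}) gives $\sigma(G)V=V\pi(G)$. So $V$ intertwines $\pi$ and $\sigma$ on a self adjoint generating set, hence everywhere, and $\phi=V^*\sigma(\cdot)V=\pi$.
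\end{proof}

\section{Uniform rigidity}\label{S:ur}

For a tuple $u$ of unitary operators, let
$$
E(u)=\spn\{\one,T(u)\}.
$$
Given two $n$-tuples $u$ and $v$, let $\iota_{u,v}:E(u)\to E(v)$ be the unital linear map that carries $T(u)$ to $T(v)$. We now show that $E(u)$ determines the matrix norms of $\spn\{u_1,\dots,u_n\}$, with a modulus of continuity that is independent of $u$. The proof adapts Arveson's passage to the algebra of bounded sequences modulo null sequences \cite[Theorem 2.1]{Arv11}. Here both representations vary with the index, and the maps need not be positive.

\begin{thm}\label{urThm1}
For every $n\geq1$ and $\epsilon>0$ there is an $\eta\in(0,\epsilon]$ with the following property. If $u$ and $v$ are $n$-tuples of unitaries on Hilbert spaces $H$ and $K$, and $\|\iota_{u,v}\|_{\cb}\leq1+\eta$, then
\begin{equation}\label{urEq1}
\Bigl\|\sum_{j=1}^na_j\otimes v_j\Bigr\|\leq
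(1+\epsilon)\Bigl\|\sum_{j=1}^na_j\otimes u_j\Bigr\|+\epsilon\sum_{j=1}^n\|a_j\|
\end{equation}
for all square matrices $a_1,\dots,a_n$ of a common size.
\end{thm}

\begin{proof}
We claim that there is an $\eta\in(0,\epsilon]$ such that, for all $u$ and $v$, every linear extension $\phi:M_r(\B(H))\to M_r(\B(K))$ of $\iota_{u,v}$ with $\|\phi\|_{\cb}\leq1+\eta$ satisfies
\begin{equation}\label{urEq2}
\max_{1\leq j\leq n}\|\phi(e_{00}\otimes u_j)-e_{00}\otimes v_j\|\leq\epsilon .
\end{equation}

If not, there are tuples $u^k$ on $H_k$ and $v^k$ on $K_k$, and extensions $\phi_k$ of $\iota_{u^k,v^k}$ with $\|\phi_k\|_{\cb}\leq1+1/k$, such that (\ref{urEq2}) fails for every $k$. Let $g=(g_1,\dots,g_n)$ be the canonical unitaries of the full group $C^*$-algebra $C^*(\mathbb F_n)$, and put $A=M_r(C^*(\mathbb F_n))$. The tuples $u^k$ and $v^k$ determine representations $\pi_k$ and $\rho_k$ of $A$, with $\pi_k(T(g))=T(u^k)$ and $\rho_k(T(g))=T(v^k)$. Form the $C^*$-algebra
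$$
Q=\prod_kM_r(\B(K_k))\Big/\bigoplus_kM_r(\B(K_k)),
$$
and define $\psi,\rho:A\to Q$ by
$$
\psi(x)=\bigl[(\phi_k(\pi_k(x)))_k\bigr],\qquad\rho(x)=\bigl[(\rho_k(x))_k\bigr].
$$
The norm of a matrix over $Q$ is the upper limit of the norms of a representing sequence. Hence $\psi$ is a unital complete contraction, and is therefore UCP. The map $\rho$ is a unital $*$-homomorphism, and $\psi(T(g))=\rho(T(g))$. After representing $Q$ faithfully, Proposition \ref{hpProp1} gives $\psi=\rho$. Evaluating at $e_{00}\otimes g_j$, we find that
$$
\lim_{k\to\infty}\|\phi_k(e_{00}\otimes u^k_j)-e_{00}\otimes v^k_j\|=0,\qquad 1\leq j\leq n.
$$
This contradiction proves the claim.

Now suppose that $\|\iota_{u,v}\|_{\cb}\leq1+\eta$, and extend $\iota_{u,v}$ to a map $\phi:M_r(\B(H))\to M_r(\B(K))$ with the same completely bounded norm. By (\ref{urEq2}),
$$
\Bigl\|\sum_ja_j\otimes e_{00}\otimes v_j\Bigr\|
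\leq\Bigl\|\sum_ja_j\otimes\phi(e_{00}\otimes u_j)\Bigr\|+\epsilon\sum_j\|a_j\|,
$$
and (\ref{urEq1}) follows since $\|\phi\|_{\cb}\leq1+\epsilon$.
\end{proof}

\section{Applications I: Nonseparability}\label{S:ns}

We need the following result of Haagerup and Thorbj{\o}rnsen \cite[Section 9]{HT}, which computes a constant introduced in \cite{JP}. A bar denotes the entrywise complex conjugate.

\begin{thm}\label{nsThm1}
Let $n\geq3$ and $C>2\sqrt{n-1}$. There are $n$-tuples $w^1,w^2,\dots$ of unitary matrices, of sizes depending on the upper index, such that
$$
\Bigl\|\sum_{j=1}^n\overline{w^m_j}\otimes w^{m'}_j\Bigr\|\leq C,\qquad m\neq m'.
$$
\end{thm}

For $m=m'$ this norm is $n$. Indeed, the operator can be identified with $x\mapsto\sum_jw^m_jx(w^m_j)^*$ on the Hilbert--Schmidt matrices, and the identity matrix is an eigenvector.

Let $\mathcal I$ be the collection of all sets $\omega\subseteq\mathbb N$ that contain exactly one of $2m-1$ and $2m$ for each $m\geq1$. It has cardinality $2^{\aleph_0}$, and none of its members contains another. For $\omega\in\mathcal I$ put
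$$
u^\omega_j=\bigoplus_{m\in\omega}w^m_j,\qquad1\leq j\leq n.
$$
Given $\omega\neq\omega'$, choose $m\in\omega'\setminus\omega$. The unitary matrices $a_j=\overline{w^m_j}$ then satisfy
\begin{equation}\label{nsEq1}
\Bigl\|\sum_ja_j\otimes u^{\omega'}_j\Bigr\|=n,\qquad
\Bigl\|\sum_ja_j\otimes u^{\omega}_j\Bigr\|\leq C .
\end{equation}

The next lemma passes from distinguished isomorphisms to arbitrary ones. Like the construction just given, it follows \cite{JP}.

\begin{lem}\label{nsLem1}
Let $E_\omega$, $\omega\in\mathcal I$, be $d$-dimensional operator spaces, each with a distinguished ordered basis, and let $\iota_{\omega,\omega'}:E_\omega\to E_{\omega'}$ carry basis to basis. Suppose that $\|\iota_{\omega,\omega'}\|_{\cb}\geq c>1$ whenever $\omega\neq\omega'$.
\begin{enumerate}
\item[(i)] If $X$ is a separable operator space, then for all but countably many $\omega$ one has $d_{\cb}(E_\omega,F)\geq c$ for every $d$-dimensional $F\subseteq X$.
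\item[(ii)] There is a subfamily of cardinality $2^{\aleph_0}$ whose mutual distances $d_{\cb}$ are at least $c$.
\item[(iii)] $\delta(d)\geq c$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): If this fails, then there are a number $c'<c$ and uncountably many $\omega$ that admit isomorphisms $\phi_\omega:E_\omega\to F_\omega\subseteq X$ with $\|\phi_\omega\|_{\cb}\leq1$ and $\|\phi_\omega^{-1}\|_{\cb}\leq c'$. Let $f^\omega\in X^d$ be the image of the distinguished basis. Since $X^d$ is separable, one of these indices $\omega$ has the property that $f^\omega$ can be approximated arbitrarily well by tuples $f^{\omega'}$ with $\omega'\neq\omega$. Let $f_1^*,\dots,f_d^*$ be the coordinate functionals of the basis $f^\omega$ of $F_\omega$. The map $\psi:F_\omega\to F_{\omega'}$ carrying $f^\omega$ to $f^{\omega'}$ satisfies
$$
\|\psi\|_{\cb}\leq1+\sum_{j=1}^d\|f_j^*\|\,\|f^\omega_j-f^{\omega'}_j\|,
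$$
which is less than $c/c'$ for a suitable $\omega'$. Then $\iota_{\omega,\omega'}=\phi_{\omega'}^{-1}\psi\phi_\omega$ has completely bounded norm less than $c$, a contradiction.

(ii): Join $\omega$ and $\omega'$ by an edge when $d_{\cb}(E_\omega,E_{\omega'})<c$. By (i) with $X=E_\omega$, every vertex has countably many neighbors. Hence the connected components are countable, and there are $2^{\aleph_0}$ of them. Choose one vertex from each.

(iii): Given a countable set $\mathcal N\subseteq OS_d$, apply (i) to the $c_0$-direct sum of its members.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inThm1}]
Take $n=3$ and $C=2.9>2\sqrt2$ in Theorem \ref{nsThm1}. Let $\eta$ be given by Theorem \ref{urThm1} for $n=3$ and $\epsilon=0.01$. Give the two-dimensional space $E_\omega=E(u^\omega)$ the basis $(\one,T(u^\omega))$. If $\omega\neq\omega'$ and $\|\iota_{\omega,\omega'}\|_{\cb}\leq1+\eta$, then (\ref{urEq1}) and (\ref{nsEq1}) give
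$$
3\leq1.01\cdot2.9+0.03=2.959,
$$
which is false. Hence Lemma \ref{nsLem1} applies with $d=2$ and $c=1+\eta$, and both assertions follow.
\end{proof}

\begin{rem}[Operator systems]
The three-dimensional operator systems spanned by $\one$, $T(u^\omega)$ and $T(u^\omega)^*$ satisfy the hypothesis of Lemma \ref{nsLem1} with the same $c$, because their canonical isomorphisms extend the maps $\iota_{\omega,\omega'}$. So they too form a nonseparable set.
\end{rem}

\section{Applications II: Tensors of rank two}\label{S:rt}

The next result shows that, once matrices are allowed, tensors of rank two detect any difference between the two norms. Its proof is the linearization argument of \cite{PisK}, with a hyperrigid generator in place of a family of unitaries. Hyperrigidity is used in a similar way in \cite{Har1} and \cite{Har2}.

\begin{thm}\label{rtThm1}
Let $A$ and $B$ be $C^*$-algebras such that the minimal and maximal norms on $A\otimes B$ differ. Then there are integers $r,s$ and elements $T\in M_r(A)$ and $b_0,b_1\in M_s(B)$ such that, in $M_r(A)\otimes M_s(B)$,
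$$
\|\one\otimes b_0+T\otimes b_1\|_{\max}>\|\one\otimes b_0+T\otimes b_1\|_{\min}.
$$
\end{thm}

\begin{proof}
Suppose that the two norms agree on all such tensors, and fix $z\in A\otimes B$. Since the unitaries span $A$, there is a tuple $u=(u_1,\dots,u_n)$ of unitaries in $A$ with $z\in C^*(u)\otimes B$. Put $r=n+2$. Represent $M_r(A)\otimes_{\max}B$ faithfully on a Hilbert space $H$, and let $\pi$ and $\rho$ be the resulting commuting representations of $M_r(A)$ and $B$.

The $s\times s$ matrices over the unital space $E(u)\otimes B$ are exactly the tensors $\one\otimes b_0+T(u)\otimes b_1$ with $b_0,b_1\in M_s(B)$. Our supposition therefore makes the map $x\otimes b\mapsto\pi(x)\rho(b)$ completely contractive on
$$
E(u)\otimes B\subseteq M_r(A)\otimes_{\min}B.
$$
Extend it to a UCP map $\phi:M_r(A)\otimes_{\min}B\to\B(H)$. By Proposition \ref{hpProp1}, $\phi(x\otimes\one)=\pi(x)$ for all $x\in M_r(C^*(u))$. Since $\phi(\one\otimes b)=\rho(b)$, the algebra $\one\otimes B$ lies in the multiplicative domain of $\phi$. Hence
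$$
\phi(x\otimes b)=\pi(x)\rho(b),\qquad x\in M_r(C^*(u)),\quad b\in B.
$$
It follows that
$$
\|z\|_{\max}=\|e_{00}\otimes z\|_{\max}=\|\phi(e_{00}\otimes z)\|\leq\|z\|_{\min}.
$$
As $z$ was arbitrary, this contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inThm2}]
The minimal and maximal norms on $\B(\ell^2)\otimes\B(\ell^2)$ differ \cite{JP}, and $M_r(\B(\ell^2))$ is isomorphic to $\B(\ell^2)$ for every $r$. Apply Theorem \ref{rtThm1}.
\end{proof}

\part{Upper bounds}

\section{Growth and the maximal norm}\label{S:gr}

We begin with the square root estimate that underlies the right side of (\ref{inEq1}). It is essentially known (see \cite{JP}). We include a short proof that is valid for all pairs of $C^*$-algebras.

\begin{lem}\label{grLem1}
Let $A,B$ be $C^*$-algebras and let $W\subseteq A$ be a subspace of dimension $N$. Then $\|s\|_{\max}\leq\sqrt N\,\|s\|_{\min}$ for every $s\in W\otimes B$.
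\end{lem}

\begin{proof}
Let $\pi$ and $\rho$ be commuting representations of $A$ and $B$ on $H$, and let $\xi,\zeta\in H$ be unit vectors. Consider the positive semidefinite sesquilinear forms on $W$ given by
$$
q_1(a,a')=\langle\pi(a'^*a)\xi,\xi\rangle,\qquad
q_2(a,a')=\langle\pi(aa'^*)\zeta,\zeta\rangle .
$$
There is a basis $a_1,\dots,a_N$ of $W$ that is orthogonal for both forms. To find one, split off the null space of $q_1+q_2$, and on a complement diagonalize $q_1$ with respect to the inner product $q_1+q_2$.

Write $s=\sum_ja_j\otimes b_j$, and put
$$
x_j=\|\pi(a_j)\xi\|\,\|\rho(b_j)\xi\|,\qquad
y_j=\|\pi(a_j)^*\zeta\|\,\|\rho(b_j)^*\zeta\| .
$$
The vectors $\pi(a_j)\xi$ are mutually orthogonal, and so are the vectors $\pi(a_j)^*\zeta$. Computing in $H\otimes H$, we get
\begin{align*}
\sum_jx_j^2&=\|(\pi\otimes\rho)(s)(\xi\otimes\xi)\|^2\leq\|s\|_{\min}^2,\\
\sum_jy_j^2&=\|(\pi\otimes\rho)(s)^*(\zeta\otimes\zeta)\|^2\leq\|s\|_{\min}^2 .
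\end{align*}
Since $\pi(a_j)$ and $\rho(b_j)$ commute, the number $z_j=\langle\pi(a_j)\rho(b_j)\xi,\zeta\rangle$ obeys both of the estimates
$$
|z_j|\leq\|\rho(b_j)\xi\|\,\|\pi(a_j)^*\zeta\|,\qquad
|z_j|\leq\|\pi(a_j)\xi\|\,\|\rho(b_j)^*\zeta\| .
$$
Multiplying them gives $|z_j|^2\leq x_jy_j$. Hence
$$
\Bigl|\sum_jz_j\Bigr|\leq\frac12\sum_j(x_j+y_j)\leq\sqrt N\,\|s\|_{\min}.
$$
The assertion follows on taking the supremum over $\pi,\rho,\xi,\zeta$.
\end{proof}

We will apply this lemma to polynomials in $t^*t$ rather than to $t$ itself, so we need to know how fast their ranks can grow.

\begin{defn}
Let $E$ be a finite dimensional subspace of a $C^*$-algebra. For $k\geq1$, let $W_k(E)$ be the linear span of $\one$ and all products
$$
a_1^*a_2\,a_3^*a_4\cdots a_{2l-1}^*a_{2l},\qquad a_j\in E,\quad1\leq l\leq k.
$$
The \emph{growth} of $E$ is the number
$$
\gamma(E)=\liminf_{k\to\infty}\bigl(\dim W_k(E)\bigr)^{1/2k}\geq1 .
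$$
\end{defn}

\begin{thm}\label{grThm1}
Let $A,B$ be $C^*$-algebras and let $E\subseteq A$ be a finite dimensional subspace with growth $\gamma=\gamma(E)$. Then
\begin{equation}\label{grEq1}
\|t\|_{\max}\leq\frac{\gamma+1}{2\sqrt\gamma}\,\|t\|_{\min},\qquad t\in E\otimes B.
\end{equation}
\end{thm}

\begin{proof}
We may assume that $\|t\|_{\min}=1$, and we write $\|t\|_{\max}=\cosh\theta$ with $\theta\geq0$. The Chebyshev polynomial of degree $2k$ is even. Hence there is a real polynomial $P_k$ of degree $k$ such that
$$
P_k(\cos^2z)=\cos2kz,\qquad z\in\mathbb C .
$$
In particular, $|P_k|\leq1$ on $[0,1]$, and $P_k(\cosh^2\theta)=\cosh2k\theta$.

Consider the tensor $s_k=P_k(t^*t)$, which belongs to $W_k(E)\otimes B$. The spectrum of $t^*t$ in $A\otimes_{\min}B$ lies in $[0,1]$, so $\|s_k\|_{\min}\leq1$. The spectrum of $t^*t$ in $A\otimes_{\max}B$ contains $\cosh^2\theta$, so $\|s_k\|_{\max}\geq\cosh2k\theta$. Lemma \ref{grLem1} now gives
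$$
\tfrac12e^{2k\theta}\leq\cosh2k\theta\leq\bigl(\dim W_k(E)\bigr)^{1/2}.
$$
Taking $k$th roots and letting $k\to\infty$, we obtain $e^{2\theta}\leq\gamma$. Therefore
$$
\|t\|_{\max}=\cosh\theta\leq\tfrac12\bigl(\gamma^{1/2}+\gamma^{-1/2}\bigr),
$$
which is (\ref{grEq1}).
\end{proof}

\begin{cor}\label{grCor1}
Let $E\subseteq A$ have dimension at most $n$, where $n\geq2$, and let $t\in E\otimes B$. Then
$$
\|t\|_{\max}\leq\kappa(n+1)\|t\|_{\min}.
$$
If $E$ is spanned by $n$ unitaries, then $\|t\|_{\max}\leq\kappa(n)\|t\|_{\min}$.
\end{cor}

\begin{proof}
The constant in (\ref{grEq1}) increases with $\gamma\geq1$, and it equals $\kappa(m+1)$ when $\gamma=m$. In general $\dim W_k(E)\leq(k+1)n^{2k}$, so $\gamma(E)\leq n$.

If $E$ is spanned by unitaries $u_1,\dots,u_n$, then adjacent factors with equal indices cancel. So $W_k(E)$ is spanned by $\one$ and the words
$$
u_{j_1}^*u_{j_2}\cdots u_{j_{2l-1}}^*u_{j_{2l}},\qquad 1\leq l\leq k,
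$$
in which consecutive indices are distinct. There are at most $kn(n-1)^{2k-1}$ of these, and hence $\gamma(E)\leq n-1$.
\end{proof}

\begin{rem}[Relation to other growth estimates]
The case $\gamma=1$ of Theorem \ref{grThm1} corresponds to the theorem of Kirchberg and Vaillant \cite{KV} that $C^*$-algebras of subexponential growth are nuclear, and the device of applying a rank estimate to high powers belongs to that circle of ideas. Powers of $t^*t$ would give only $\sqrt\gamma$ in (\ref{grEq1}). The improvement comes from the Chebyshev polynomials, whose use in this way is familiar from random walks \cite{Car}. For a symmetric random walk on a group, the corresponding inequality between spectral radius and growth is due to Gou\"ezel, Math\'eus and Maucourant \cite{GMM}.
\end{rem}

\section{Applications III: Exactness and lifting}\label{S:ex}

The following standard observation turns estimates of the maximal norm into liftings.

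\begin{lem}\label{exLem1}
Let $A,B$ be $C^*$-algebras, let $J\subseteq B$ be a closed ideal, and let $E\subseteq A$ be a subspace. For every $t\in E\otimes(B/J)$ and $\epsilon>0$, there is a preimage $\tilde t\in E\otimes B$ of $t$ such that
$$
\|\tilde t\|_{\min}\leq\|t\|_{A\otimes_{\max}(B/J)}+\epsilon .
$$
\end{lem}

\begin{proof}
Choose any preimage $t_0\in E\otimes B$ and an approximate unit $(e_\alpha)$ for $J$. Each
$$
t_\alpha=t_0\,(\one\otimes(\one-e_\alpha))
$$
is again a preimage of $t$ in $E\otimes B$. Since $(\one\otimes e_\alpha)$ is an approximate unit for $A\otimes_{\min}J$, the numbers $\|t_\alpha\|_{\min}$ converge to the norm of $t_0$ in $(A\otimes_{\min}B)/(A\otimes_{\min}J)$. This quotient norm defines a $C^*$-seminorm on $A\otimes(B/J)$, so it is dominated by the maximal norm.
\end{proof}

We use Pisier's description of the exactness constant (\cite{PisEx}; see also \cite[Chapter 17]{PisBook}). Let $\mathcal K$ be the compact operators on $\ell^2$. For finite dimensional $E$, $\ex(E)$ is the least number $c$ such that every $t\in E\otimes(\B(\ell^2)/\mathcal K)$ has, for each $\epsilon>0$, a preimage in $E\otimes\B(\ell^2)$ of minimal norm at most $c\|t\|_{\min}+\epsilon$.

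\begin{thm}\label{exThm1}
Let $E$ be an operator space of dimension $n\geq2$. Then
\begin{enumerate}
\item[(i)] $\ex(E)\leq\Lambda(n)\leq(n+1)/(2\sqrt n)$.
\item[(ii)] For every $\epsilon>0$, every complete contraction from $E$ into a quotient $C^*$-algebra $B/J$ lifts to a linear map $E\to B$ of completely bounded norm at most $(n+1)/(2\sqrt n)+\epsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
A tensor of rank at most $n$ lies in $F\otimes B$ for some subspace $F$ of dimension at most $n$. So Corollary \ref{grCor1} gives $\Lambda(n)\leq\kappa(n+1)$.

(i): Embed $E$ in a $C^*$-algebra $A$. Every element of $E\otimes(\B(\ell^2)/\mathcal K)$ has rank at most $n$. Hence Lemma \ref{exLem1} and Pisier's description give $\ex(E)\leq\Lambda(n)$.

(ii): Let $E^\prime$ be the operator space dual of $E$. For every operator space $Y$, the completely bounded maps $E\to Y$ are isometrically identified with $E^\prime\otimes_{\min}Y$. Apply Lemma \ref{exLem1} and Corollary \ref{grCor1} to $E^\prime$.
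\end{proof}

\begin{cor}\label{exCor1}
For $n\geq2$, the largest exactness constant of an operator space spanned by $n$ unitaries is exactly $n/(2\sqrt{n-1})$.
\end{cor}

\begin{proof}
The upper bound follows as in Theorem \ref{exThm1}, from the second assertion of Corollary \ref{grCor1}. The span of the canonical unitaries of $C^*(\mathbb F_n)$ has exactness constant at least $n/(2\sqrt{n-1})$ by \cite{PisEx}.
\end{proof}

\section{Sharpness of the estimates}\label{S:sh}

Free unitaries give the lower bound $\kappa(n)$. For general $C^*$-algebras one can come closer to $\kappa(n+1)$ by using Wang's free orthogonal quantum group $O_n^+$ \cite{Wang}.

We recall the facts that we need. The reduced $C^*$-algebra $A$ of $O_n^+$ is generated by self adjoint elements $v_{jk}$, $1\leq j,k\leq n$, that form an orthogonal matrix. Its Haar state $\tau$ is a faithful trace. There are a $*$-homomorphism $\Delta:A\to A\otimes_{\min}A$ and a $*$-antiautomorphism $R$ of $A$ such that
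$$
\Delta(v_{jk})=\sum_{l=1}^nv_{jl}\otimes v_{lk},\qquad R(v_{jk})=v_{kj}.
$$
Banica, Collins and Zinn-Justin \cite{BCZ} proved that the distribution of $v_{11}$ with respect to $\tau$ has support $[-2/\sqrt{n+2},\,2/\sqrt{n+2}]$.

\begin{prop}\label{shProp1}
For every $n\geq2$, $\Lambda(n)\geq\frac12\sqrt{n+2}$.
\end{prop}

\begin{proof}
The assertion is trivial for $n=2$, so let $n\geq3$. The tensor
$$
t=\sum_{l=1}^nv_{1l}\otimes v_{l1}=\Delta(v_{11})
$$
has rank at most $n$. Since $\tau$ is faithful, $\|t\|_{\min}\leq\|v_{11}\|=2/\sqrt{n+2}$. On the other hand, the formula $(a\otimes b)\cdot x=axR(b)$ defines a representation of $A\otimes_{\max}A$ on $L^2(A,\tau)$, and
$$
t\cdot\one=\sum_{l=1}^nv_{1l}^2=\one.
$$
Hence $\|t\|_{\max}\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inThm3}]
Theorem \ref{exThm1} gives $e(n)\leq\Lambda(n)\leq\kappa(n+1)$, and $\lambda(n)\leq\Lambda(n)$ by definition. The $n$-dimensional subspaces of matrix algebras form a separable subset of $OS_n$, so $\delta(n)\leq e(n)$. The inequality $\lambda(n)\geq\kappa(n)$ is the result of \cite{JP} and \cite{HT} quoted in (\ref{inEq1}).

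The bound $\delta(n)\geq\kappa(n)$ is also part of (\ref{inEq1}), and it can be read off from Section \ref{S:ns}. Let $n\geq3$ and $2\sqrt{n-1}<C<n$. Let $E_\omega$ have the basis $u^\omega_j\oplus f_j$, $1\leq j\leq n$, where $f_1,\dots,f_n$ are the minimal projections of $\mathbb C^n$. These extra summands ensure linear independence, and they do not affect (\ref{nsEq1}) because $C>1$. So Lemma \ref{nsLem1} applies with $c=n/C$. Now let $C$ decrease to $2\sqrt{n-1}$.

For $n=2$, Theorem \ref{inThm1} gives $\delta(2)>1$ and Theorem \ref{inThm2} gives $\lambda(2)>1$, while $\kappa(3)=3/(2\sqrt2)$. The asymptotic formula holds because $\kappa(n)$ and $\kappa(n+1)$ are both $\frac12\sqrt n+O(n^{-1/2})$. Finally, (\ref{inEq2}) follows from Proposition \ref{shProp1} and the identity $4\kappa(n+1)^2=n+2+1/n$.
\end{proof}

\begin{rem}[Exact values]
Free unitaries are never extremal for $\Lambda(n)$. Indeed, $\Lambda(n)>\kappa(n)$ holds for $n\geq3$ by Proposition \ref{shProp1}, and for $n=2$ by Theorem \ref{inThm2}. We do not know whether $\Lambda(n)=\kappa(n+1)$, or whether the four constants coincide.

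The constant $c$ of Theorem \ref{inThm1} was obtained by contradiction, and we have not computed it. It cannot exceed $\kappa(3)^2=9/8$. For given $\epsilon>0$, two members of any uncountable family in $OS_2$ lie within $\kappa(3)+\epsilon$ of the same member of a suitable countable set.
\end{rem}

\end{document}
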